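\documentclass[a4paper]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\K}{\mathbb{K}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[On the gonality of canonical curves]{On the gonality of canonical curves of once-punctured torus bundles and two-bridge knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

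\begin{abstract}
Let $M$ be a hyperbolic once-punctured torus bundle with primitive monodromy, or the complement of a hyperbolic two-bridge knot. This paper shows that every canonical curve of $\SL(2,\C)$--characters or $\PSL(2,\C)$--characters of $M$ has gonality at least $c\exp(\vol(M)^c)$, where $c>0$ is an absolute constant. In particular, the genus grows faster than any polynomial in the volume, and hyperelliptic canonical curves occur only at bounded volume. The proof needs no information on how the character variety decomposes into components. It analyses the branching of the boundary trace near one carefully chosen reducible character of the once-punctured torus.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be an orientable one-cusped hyperbolic $3$--manifold of finite volume. A \textbf{canonical curve} of $M$ is a Zariski component of its $\SL(2,\C)$-- or $\PSL(2,\C)$--character variety that contains a discrete and faithful character. This paper relates the volume of $M$ to the genus of such a curve, and to its \textbf{gonality} $\gamma$, the least degree of a non-constant rational function on it.

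Macasieb, Petersen and van Luijk~\cite{MPL} computed the genus for double twist knots, and Baker and Petersen~\cite{BP} for once-punctured torus bundles of tunnel number one. Answering a question of Reid, Tillmann and Yao~\cite{TY} found bundles whose canonical curves of $\PSL(2,\C)$--characters have unbounded genus. They also observed that the curves of fibre characters in their examples are all rational, elliptic or hyperelliptic. Petersen and Reid~\cite{PR} proved that gonality stays bounded when one cusp of a two-cusped manifold is filled, and that it is unbounded for double twist knots.

Each of these families has bounded volume, and the lower bounds come from explicit equations. In general one does not know how the character variety decomposes, so an estimate for the whole variety says little about the canonical curve. Our main result bounds this curve directly. Call a monodromy \textbf{primitive} if its image in $\PSL(2,\Z)$ is not a proper power.

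\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Suppose $M$ is a hyperbolic once-punctured torus bundle with primitive monodromy, or the complement of a hyperbolic two-bridge knot. Then every canonical curve $X_0$ of $M$ satisfies
\[
\gamma(X_0)\ \ge\ c\,\exp\big(\vol(M)^c\big).
\]
\end{theorem}

The genus of $X_0$ is at least $2\gamma(X_0)-3$, and every non-constant trace function on $X_0$ has degree at least $\gamma(X_0)$. So these quantities also grow superpolynomially with the volume. The J\o rgensen--Thurston theorem~\cite[Chapter 5]{Th} now gives a partial converse to the theorem of Petersen and Reid. It also shows that the hyperelliptic behaviour seen in~\cite{TY} cannot persist.

\begin{corollary}
For each $d$, the manifolds in Theorem~\ref{thm:main} that have a canonical curve of genus or gonality at most $d$ have bounded volume. Hence they are Dehn fillings of finitely many cusped manifolds.
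\end{corollary}

Primitivity cannot be dropped, and the exponent cannot exceed one (Remark~\ref{rem:sharp}). The exponent that the proof gives is very small, and we do not know whether the growth is always exponential.

Theorem~\ref{thm:main} follows from a statement about the character variety $X(S)=\C^3$ of the once-punctured torus $S$. Write $\pi_1(S)=\langle a,b\rangle$, and let $F_n$ be the polynomial automorphism of $X(S)$ induced by the change of basis $(a,b)\mapsto(b,ab^n)$. A sequence $(a_i)_{i\in\Z}$ of positive integers defines polynomial maps $P_i=(x_{i-1},x_i,z_i)$ by
\[
P_1=(\tr a,\tr b,\tr ab),\qquad P_{i+1}=F_{a_i}\circ P_i .
\]
A \textbf{cycle} is an irreducible curve $C\subset X(S)$ together with a periodic sequence $(a_i)$ such that the sequence of restrictions $P_i|_C$ is also periodic. Its \textbf{length} is the number of distinct maps $P_i|_C$.

\begin{theorem}\label{thm:cycle}
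There is an absolute constant $c>0$, and for each $a_*$ a number $p_0$, with the following property. Suppose $C$ is a cycle of length $p\ge p_0$, and that $x_i$ is non-constant on $C$ whenever $a_i>a_*$. Then $\gamma(C)\ge\exp(p^c)$.
\end{theorem}

Following~\cite{TY}, let $X_\varphi(S)\subset X(S)$ be the fixed point set of a mapping class $\varphi$.

\begin{corollary}\label{cor:periodic}
Suppose $\varphi$ is pseudo-Anosov and $k$ is sufficiently large. Then every irreducible curve in $X_{\varphi^k}(S)$ that lies in no $X_{\varphi^j}(S)$ with $0<j<k$ has gonality at least $\exp(k^c)$.
\end{corollary}

This is an analogue of results of Doyle and Poonen~\cite{DP} and of Ji and Xie~\cite{JX}, who show that the gonality of dynatomic curves tends to infinity in a fixed one-parameter family of endomorphisms. Theorem~\ref{thm:main} requires a bound that is uniform over the whole mapping class group. The proof of Theorem~\ref{thm:cycle} has three steps.

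\textbf{First step.} At a reducible character on $C$, each $P_i$ is described by a pair of rational angles. In Section~\ref{sec:reducible} we find one such character at which many of these pairs are distinct and satisfy no short linear relation. A Galois conjugation then moves many of them close to the origin.

\textbf{Second step.} Let $\kappa=\tr[a,b]-2$. In Sections~\ref{sec:osc} and~\ref{sec:roots} we show that each suitably placed pair produces an approximate square root of $\kappa-\kappa_j$, for a constant $\kappa_j$. The approximation holds on a whole connected component of a set $\{|\kappa|<r^4\}$.

\textbf{Third step.} If there are $m$ such square roots with well separated $\kappa_j$, then their signs can be changed independently by analytic continuation. In Section~\ref{sec:cube} we deduce that the gonality is exponential in $m$.

Section~\ref{sec:canonical} applies Theorem~\ref{thm:cycle} to bundles and to two-bridge knots.

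\section{Preliminaries}

This section fixes notation and recalls standard material. Throughout the paper, constants implied by $O(\cdot)$ are absolute, and $|\xi|$ is the maximum norm of an integer vector $\xi$. We write $\T=\R/2\pi\Z$, and $T_d$ is the polynomial with $T_d(2\cos w)=2\cos dw$.

\subsection{Gonality and canonical curves}\label{sec:basic}

If $C\to C'$ is a dominant rational map of degree $d$ between irreducible curves, then $\gamma(C')\le\gamma(C)\le d\,\gamma(C')$; see~\cite{PR}. Gonality is invariant under field automorphisms of $\C$.

Each canonical curve of $\PSL(2,\C)$--characters is the image of a canonical curve of $\SL(2,\C)$--characters under a map of degree at most $|H^1(M;\Z_2)|$; see~\cite[\S2.1]{TY}. For our manifolds this is at most $8$, so it suffices to prove Theorem~\ref{thm:main} for $\SL(2,\C)$. The trace of a non-trivial peripheral element is non-constant on a canonical curve~\cite[Proposition 1.1.1]{CGLS}.

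\subsection{The character variety of the free group of rank two}

In the coordinates $(x,y,z)=(\tr a,\tr b,\tr ab)$ we have $\kappa=x^2+y^2+z^2-xyz-4$. Equivalently,
\begin{equation}\label{eq:square}
(2z-xy)^2=(x^2-4)(y^2-4)+4\kappa .
\end{equation}
The function $\kappa$ is invariant under changes of basis. A primitive vector $v\in H_1(S)=\Z^2$ is represented by a unique conjugacy class of primitive elements, and we denote its trace by $I_v=I_{-v}$. This class contains a word whose length is the $\ell^1$--norm of $v$, and that length bounds the degree of the polynomial $I_v$. The group $H^1(S;\Z_2)$ acts on $X(S)$ by \textbf{sign changes}, each affecting an even number of coordinates.

We have $F_n(x,y,z)=(y,u_n,u_{n+1})$, where $u_0=x$, $u_1=z$ and $u_{j+1}=yu_j-u_{j-1}$. If $y=\lambda+\lambda^{-1}\ne\pm2$, then
\begin{equation}\label{eq:fan}
u_j=A\lambda^j+B\lambda^{-j},\qquad AB=1-\frac{\kappa}{y^2-4}.
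\end{equation}

The reducible characters form the Cayley cubic $\{\kappa=0\}$. They are given by $\tr g=2\cos\theta([g])$, where $\theta\in\Hom(\Z^2,\C/2\pi\Z)$ is unique up to sign. This parametrisation is a local isomorphism except at the four nodes $2\theta=0$, which are permuted transitively by the sign changes.

Near the node $(2,2,2)$, regard $2-x$, $2-y$, $2-z$ as the values at $[a]$, $[b]$, $[ab]$ of a quadratic form $\mathsf q$ on $\Z^2$. The lowest order term of $\kappa$ is the discriminant of $\mathsf q$. The linear term of $2-\tr g$ is $\mathsf q([g])$: this holds for forms of rank one by the previous paragraph, and these span all forms. Applying the formula for the commutator trace to $g,h\in\pi_1(S)$ therefore shows that
\begin{equation}\label{eq:third}
\tr[g,h]-2-\det([g],[h])^2\,\kappa\quad\text{vanishes to order at least three at }(2,2,2).
\end{equation}

\subsection{Cycles}

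Given $(a_i)$, put $v_0=[a]$, $v_1=[b]$ and $v_{i+1}=v_{i-1}+a_iv_i$. Each pair $(v_{i-1},v_i)$ is a basis of $\Z^2$, no two of the $v_i$ are parallel, and
\[
x_i=I_{v_i},\qquad z_i=I_{v_{i-1}+v_i}.
\]
Let $\bar z_i=x_{i-1}x_i-z_i$ and $\bar P_i=(x_i,x_{i-1},\bar z_i)$. Then $F_{a_i}\circ\bar P_{i+1}=\bar P_i$, so the set-up is symmetric under \textbf{reversal} of the indices.

In Sections~\ref{sec:reducible} and~\ref{sec:branching}, $C$ is a cycle of length $p>6$ and $Y$ is its smooth projective model. We regard $x_i$, $z_i$ and $\kappa$ as meromorphic functions on $Y$, and put $D=\deg\kappa$. If $n$ is an even common period of $(a_i)$ and $(P_i|_C)$, then $v_i\mapsto v_{i+n}$ defines $\varphi\in\SL(2,\Z)$ with $\tr\varphi>2$, and $C\subseteq X_\varphi(S)$.

\section{Ideal points and reducible characters}\label{sec:reducible}

We first bound the degrees of the functions $x_i$. Comparing zeros with poles then gives information about their values at reducible characters.

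\subsection{Ideal points}

The first lemma is a non-archimedean form of the growth arguments for Markoff maps in~\cite{Bow}.

\begin{lemma}\label{lem:growth}
Let $P_l=(x_{l-1},x_l,z_l)$ be triples in a field with a non-archimedean absolute value, satisfying $P_{l+1}=F_{a_l}(P_l)$. Put $h_l=\log\max(1,|x_l|)$. If $\max(|x_{i-1}|,|x_i|)^2>\max(1,|\kappa|)$, then one of the following holds:
\begin{enumerate}
\item $h_i>0$, and $h_{l+1}=a_lh_l+h_{l-1}$ for all $l\ge i$;
\item $h_{i-1}>0$, and $h_{l-1}=a_lh_l+h_{l+1}$ for all $l\le i-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $z_i+\bar z_i=x_{i-1}x_i$ and $z_i\bar z_i=x_{i-1}^2+x_i^2-4-\kappa$. If $h_{i-1}$ and $h_i$ are both positive, then one of $z_i,\bar z_i$ has absolute value $\exp(h_{i-1}+h_i)$. If only one is positive, then both have this absolute value. After reversal we may thus assume $h_i>0$ and $\log|z_i|=h_{i-1}+h_i$. The recursion defining $F_{a_i}$ gives $|u_{j+1}|=|x_i||u_j|$ for $j\ge1$. Hence $h_{i+1}=a_ih_i+h_{i-1}$ and $\log|z_{i+1}|=h_i+h_{i+1}$, and (1) follows by induction.
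\end{proof}

\begin{lemma}\label{lem:degree}
We have $D>0$, and every pole of $x_i$ or $z_i$ is a pole of $\kappa$. Moreover:
\begin{enumerate}
\item $\deg x_i\le5D/a_i$ for all $i$.
\item Suppose $a_i,a_j\ge5$, that $x_i$ and $x_j$ are non-constant, and that $x_i^2\ne x_j^2$. Then $T_d(x_i)\ne T_e(x_j)$ for all integers $(d,e)\ne(0,0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the absolute value on $\C(Y)$ associated with a point of $Y$. Both conclusions of Lemma~\ref{lem:growth} contradict periodicity, so $|x_l|^2\le\max(1,|\kappa|)$ for all $l$. As $z_i$ is integral over $\C[x_{i-1},x_i,\kappa]$, this proves the first sentence. It also gives $\deg x_l\le D/2$, and hence (1) when $a_i\le4$.

Suppose $n=a_i\ge5$ and that the point is a pole of $x_i$. Apply \eqref{eq:fan} to $P_i$, extending the field so that it contains $\lambda$ with $|\lambda|=|x_i|$. Since $|u_0|,|u_n|\le|\kappa|^{1/2}$ and $A(\lambda^n-\lambda^{-n})=u_n-\lambda^{-n}u_0$, we have $|A|\le|\kappa|^{1/2}|x_i|^{-n}$ and $|B|\le|\kappa|^{1/2}$. So $|x_i^2-4-\kappa|\le|\kappa||x_i|^{2-n}<|\kappa|$. This forces $|\kappa|=|x_i|^2$, and therefore
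\begin{equation}\label{eq:pole}
|x_i^2-4-\kappa|\le|x_i|^{4-n}.
\end{equation}
If $x_i^2-4-\kappa$ is not the zero function, then it has at most $D$ zeros, and $\deg x_i\le D/(n-4)\le5D/n$. Otherwise $AB=0$. In that case $x_{i-1}\neq0$, since $x_{i-1}=0$ would give $P_i=(0,x_i,0)$ and $p\le6$. So $\lambda^{\pm1}=z_i/x_{i-1}$ lies in $\C(Y)$ and $\lambda^{\pm n}=x_{i+1}/x_{i-1}$. Hence $\deg x_i=2\deg\lambda\le2D/n$. This proves (1).

If $T_d(x_i)=T_e(x_j)$ in (2), then $d$ and $e$ are both non-zero, and $x_i$ and $x_j$ have the same poles. By \eqref{eq:pole}, the function $x_i^2-x_j^2$ vanishes at each of them. So it has a zero and no pole, and hence vanishes identically, contrary to the hypothesis.
\end{proof}

\subsection{Reducible characters}

A \textbf{reducible point} is a zero of $\kappa$ on $Y$. We attach to it a homomorphism $\theta$ describing its character, and write
\[
\theta_i=\theta(v_i),\qquad\Theta_i=(\theta_{i-1},\theta_i).
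\]
The next lemma is close to the theorem of Boyer, Luft and Zhang~\cite{BLZ} that binary dihedral characters are simple points.

\begin{lemma}\label{lem:count}
At each reducible point, $\theta$ has finite order and $\kappa$ vanishes to order at most two. In particular $\Theta_i\in\T^2$, and there are at least $D/2$ reducible points.
\end{lemma}

\begin{proof}
We have $\theta\circ\varphi=\pm\theta$ and $\det(\varphi\mp1)\ne0$, so $\theta$ has finite order. Away from the nodes, $d\kappa\ne0$, and the derivative of $\varphi$ along the Cayley cubic has the eigenvalues of $\pm\varphi$. These differ from $1$, and $\varphi$ preserves $\kappa$. By the implicit function theorem, $X_\varphi(S)$ is locally a smooth curve with coordinate $\kappa$.

At a node, replace $\varphi$ by a power that commutes with the sign changes. We may then assume that the node is $(2,2,2)$. There the derivative of $\varphi$ is its action on binary quadratic forms. The invariant forms make up a line, spanned by a form of non-zero discriminant. So $X_\varphi(S)$ is locally contained in a smooth curve tangent to this line, and $\kappa$ vanishes to order two on that curve.
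\end{proof}

We now use an interpolation determinant, in the spirit of Bombieri and Pila~\cite{BoP}.

\begin{proposition}\label{pro:many}
If $p$ is sufficiently large, then at some reducible point the pairs $\Theta_i$ take at least $p^{1/30}$ values.
\end{proposition}

\begin{proof}
Put $Q=\lfloor p^{1/13}\rfloor$ and $b_l=\min(a_l,Q)$. The \emph{forward window} of $i$ is the shortest string of indices $i,i+1,\dots$ over which $\prod(b_l+1)\ge Q$. The \emph{backward window} is the shortest such string $i-1,i-2,\dots$. A window has at most $1+\log_2Q$ indices, its product is at most $2Q^2$, and $b_l=a_l$ except possibly at its last index. The \emph{type} of $i$ is the pair of sequences $(b_l)$ over its two windows.

Consider a monomial $\prod x_l^{e_l}$, taken over one window of $i$, with $0\le e_l\le b_l$. It is a polynomial in the entries of $P_i$, and this polynomial depends only on the type and the exponents. Its degree is at most $2Q^2$, because the degree of $x_l$ is at most the product of the $b_{l'}+1$ over the earlier indices of the window. On $Y$, all these monomials have poles bounded by the divisor $\sum b_l(x_l)_\infty$. By Lemma~\ref{lem:degree}, this divisor has degree at most $5D(1+\log_2Q)$.

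Since $\sum_{k\ge2}k^{-2}<1$, the sum of $\prod(b_l+1)^{-2}$ over all finite sequences of positive integers converges. So there are $O(Q^4)$ possibilities for each window, and $O(Q^8)$ types. For large $p$ we can therefore choose $K>100Q^4$ distinct triples $P_i$ of the same type. View them as points on the surface $x^2+y^2+z^2-xyz-4=\kappa$ over an algebraic closure $\K$ of $\C(Y)$. Some non-zero polynomial in $\K[x,y]$ of degree at most $\sqrt{2K}$ vanishes at all of them. It cuts out a curve of degree less than $5\sqrt K$ on the surface. Hence some irreducible component $Z$ of this curve contains more than $2Q^2\deg Z$ of the points.

Take the absolute value on $\K(Z)$ associated with an ideal point of $Z$. It is trivial on $\K$, and $\max(|x|,|y|)>1$ since $z$ is integral over $\K[x,y]$. Fix an index $i$ of the chosen type, and apply Lemma~\ref{lem:growth} with the generic point of $Z$ in place of $P_i$. By reversal we may assume that (1) holds. For $l\ge i+2$,
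\[
\sum_{\substack{i\le l'<l\\ l'\equiv l\ (2)}}a_{l'}h_{l'}\le h_{l-1}<h_l .
\]
So the monomials that use only the indices of one parity in the forward window have distinct absolute values, and are linearly independent on $Z$. For one of the two parities, their number $R$ is at least $\sqrt Q$. By B\'ezout's theorem they remain independent as functions on our $K$ points. Thus we can choose $R$ of the points so that the determinant $W\in\C(Y)$ of the values of the $R$ monomials is non-zero. Bounding the poles row by row, with one row for each point, gives
\[
\deg W\le5RD(1+\log_2Q).
\]

Let $k=\lceil21(1+\log_2Q)\rceil$, and suppose that the $\Theta_i$ take at most $R/2k^3$ values at each reducible point $o$. Expand the row belonging to $P_i$ as a Taylor polynomial in $P_i-P_i(o)$. Its coefficient vectors depend only on $P_i(o)$ and a multi-index in three variables. In a non-zero term of the multilinear expansion of $W$, no coefficient vector occurs twice. There are at most $k^3$ multi-indices of order less than $k$, so at least $R/2$ rows contribute a factor that vanishes to order at least $k$ at $o$. By Lemma~\ref{lem:count}, $W$ has at least $kRD/4$ zeros, which exceeds its degree. This contradiction proves the proposition, as $R/2k^3\ge p^{1/30}$ for large $p$.
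\end{proof}

\subsection{Generic pairs}

Call $\Theta\in\T^2$ \textbf{$L$--generic} if $\xi\cdot\Theta\ne0$ for all $\xi\in\Z^2$ with $0<|\xi|\le L$.

\begin{proposition}\label{pro:generic}
Suppose $x_i$ is non-constant whenever $a_i>a_*$. If the integer $L$ is sufficiently large in terms of $a_*$, and $p\ge L^{1320}$, then at some reducible point the $\Theta_i$ take at least $L$ distinct $L$--generic values.
\end{proposition}

\begin{proof}
Suppose that every reducible point has fewer than $L$ generic values. Given a threshold $H$, call an index $l$ \emph{long} if $a_l>H$. Given also a reducible point, call an interval $[i,j]$ a \emph{run} if none of $\Theta_i,\dots,\Theta_j$ is generic and none of $i,\dots,j-1$ is long.

Assume that $\theta$ has order greater than $3L^2H$. We claim that each run satisfies $j-i\le2L^2+1$, and that there are integers $d_{i-1},\dots,d_j$, at most one of which is zero, with
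\begin{equation}\label{eq:run}
|d_l|\le L\qquad\text{and}\qquad d_l\theta_{l'}=d_{l'}\theta_l\qquad(i-1\le l,l'\le j).
\end{equation}
For each $l\in[i,j]$ there is a non-zero $\xi_l\in\ker\theta$ whose coordinates in the basis $(v_{l-1},v_l)$ are at most $L$ in absolute value. The integer $\det(\xi_l,\xi_{l+1})$ annihilates $\theta$ and has absolute value at most $3L^2H$, so it is zero. Hence all $\xi_l$ are integer multiples of one $\xi\in\ker\theta$. Put $d_l=\det(\xi,v_l)$. Then $|d_l|\le L$, at most one $d_l$ vanishes, and $d_lv_{l'}-d_{l'}v_l$ is an integer multiple of $\xi$. Summing $a_ld_l^2=d_ld_{l+1}-d_{l-1}d_l$ over $i\le l<j$ bounds $j-i$. This proves the claim. Note that if $d_l\ne0$, then by \eqref{eq:run} all angles of the run lie in a set of at most $3L^3$ elements that depends only on $\theta_l$.

\emph{Case 1: there are fewer than $L^9$ distinct functions $x_l^2$ with $a_l>L^{19}$.} Take $H=L^{19}$ and the point given by Proposition~\ref{pro:many}. There the $\theta_l$ take at least $p^{1/60}\ge L^{22}$ values, so $\theta$ has order greater than $3L^2H$. Let $\mathcal A$ be the set of angles that occur in a generic pair or at a long index. Then $|\mathcal A|\le2L+4L^9$. The index of each non-generic pair lies in a maximal run $[i,j]$, and maximality gives $\theta_{i-1},\theta_j\in\mathcal A$. One of $d_{i-1},d_j$ is non-zero. So the $\theta_l$ take only $O(L^{12})$ values, a contradiction.

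\emph{Case 2: there are at least $L^9$ such functions.} Choose $L^9$ of them, and take $H=L^4$. By periodicity, each of them equals $x_i^2$ for a long index $i$ such that the next long index $i'$ has $x_{i'}^2\ne x_i^2$. Let $\mathcal I$ be a set of $L^9$ indices obtained in this way. By Lemma~\ref{lem:degree}, $\deg x_i\le5D/L^{19}$ for $i\in\mathcal I$. So there are $O(D/L)$ reducible points at which two of these $x_i$ agree.

Say that $i\in\mathcal I$ is \emph{tied} at a reducible point if $d\theta_i=e\theta_{i'}$ for some $(d,e)$ with $0<|(d,e)|\le L$. The point is then a zero of $T_d(x_i)-T_e(x_{i'})$. By Lemma~\ref{lem:degree}, this is a non-zero function of degree at most $10D/L^3$. So each $i$ is tied at $O(D/L)$ points, and there are $O(D/L)$ points at which half or more of $\mathcal I$ is tied. By Lemma~\ref{lem:count}, we can choose a reducible point at which the $\theta_i$ with $i\in\mathcal I$ are distinct and at least half of $\mathcal I$ is untied. Here $\theta$ has order at least $L^9>3L^2H$.

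Let $i$ be untied. If $\Theta_{i+1}$ is generic, then $\theta_i$ is one of fewer than $L$ angles. Otherwise let $[i+1,j]$ be the longest run starting at $i+1$. Then $j\le i'$, and \eqref{eq:run} excludes $j=i'$. So $a_j\le H$ and $\Theta_{j+1}$ is generic. Thus $\theta_j$ and $\theta_{j-1}=\theta_{j+1}-a_j\theta_j$ lie in a fixed set of $O(L^5)$ angles. One of $d_{j-1},d_j$ is non-zero, so $\theta_i$ lies in a fixed set of $O(L^8)$ angles. But the untied indices give at least $L^9/2$ distinct angles, a contradiction.
\end{proof}

\subsection{Galois conjugates}

Galois conjugation replaces $\theta$ by a multiple $k\theta$. The following lemma is a variant of Glasner's theorem~\cite{Gl} on dilations of finite sets, and the proof uses second moments as in Alon and Peres~\cite{AP}.

\begin{lemma}\label{lem:galois}
There is an absolute constant $C_1$ such that the following holds for small $\eta>0$ and $L\ge\eta^{-C_1}$. Let $X\subset\T^2$ be a set of at least $L$ points, all $L$--generic and annihilated by $N\ge1$, and let $s_0\in\R^2$. Then there are $k\in(\Z/N)^\times$ and a line in $\R^2$ passing within $\eta$ of $s_0$, such that every point of the line is within $\eta$ of a lift of a point of $kX$.
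\end{lemma}

\begin{proof}
Rescale so that $\T=\R/\Z$. The Erd\H os--Tur\'an--Koksma inequality~\cite[Chapter 2]{KN} states that a probability measure $\nu$ on $\T$ or $\T^2$ has box discrepancy $O\big(1/H+\sum_{0<|\xi|\le H}|\hat\nu(\xi)|\big)$. If $u\in\T$ has order $n$ dividing $N$, then the mean of $e^{2\pi\mathrm{i}ku}$ over $k\in(\Z/N)^\times$ is a normalised Ramanujan sum. Its modulus is at most $1/\phi(n)=O(n^{-1/2})$, where $\phi$ is Euler's function.

Let $\nu$ be a probability measure on the $N$--torsion of $\T$, with atoms of mass at most $\rho$. The pairs $(u,u')$ whose difference has order at most $\rho^{-2/5}$ have total mass at most $\rho^{1/5}$. So the mean of $|\hat\nu(k)|^2$ is $O(\rho^{1/5})$. Markov's inequality now gives the following for large $H$.

\smallskip
$(*)$ \emph{Let $X'$ be a set of $N$--torsion points of $\T$ or $\T^2$. Suppose that for $0<|\xi|\le H$, each fibre of $\xi$ on $X'$ has at most $H^{-50}|X'|$ elements. Then $kX'$ has discrepancy $O(1/H)$ for all $k$ outside a proportion $1/H$.}
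\smallskip

Put $B=\lceil\eta^{-3}\rceil$, and let $C_1$ be large. First suppose that for every primitive $\xi$ with $|\xi|\le B$, the fibres of $\xi$ on $X$ have at most $|X|^{1/2}$ elements. Then $(*)$ applies to $X$ with $H=B$. So some $kX$ is $\eta$--dense in $\T^2$, and any line through $s_0$ will do.

Otherwise some primitive $\xi$ with $|\xi|\le B$ takes a constant value $u$ on a subset $X_1$ with more than $|X|^{1/2}$ elements. By genericity, $u$ has order greater than $L/B$. So the distribution of $ku$ has discrepancy $O(B^{-2})$, and $ku$ is within $1/B$ of $\xi\cdot s_0$ for a proportion at least $1/B$ of all $k$. Complete $\xi$ to a basis $(\xi,\xi')$ of $\Z^2$. Then $\xi'$ is injective on $X_1$, and $(*)$ applies to $\xi'\cdot X_1$ with $H=B^2$. Choose $k$ satisfying both conditions. The circle $\{s\mid\xi\cdot s=ku\}$ contains $kX_1$, passes within $1/B$ of $s_0$, has length at most $2B$, and is parametrised by $\xi'$. Hence $kX_1$ is $O(1/B)$--dense in it, and a lift of this circle is the required line.
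\end{proof}

\section{Branching near a reducible character}\label{sec:branching}

Given a reducible point $o$ and $r>0$, let $\Omega$ be the connected component of $\{|\kappa|<r^4\}\subset Y$ that contains $o$. All trace functions are holomorphic on $\Omega$ by Lemma~\ref{lem:degree}. We have no bound on the degree of $\kappa$ on $\Omega$, so the estimates in this section must be independent of it.

\subsection{Oscillation of traces}\label{sec:osc}

We measure traces with the metric
\[
\delta(x,x')=\min\{\,|w-w'| : 2\cos w=x,\ 2\cos w'=x'\,\},
\]
which induces the usual topology on $\C$. The inequality $|\sin w|\ge\frac2\pi\operatorname{dist}(w,\pi\Z)$ for $w\in\C$ gives
\begin{equation}\label{eq:holder}
\delta(x,x')\le2|x-x'|^{1/2}\qquad\text{and}\qquad|x^2-4|\ge\delta(x,\{\pm2\})^2 .
\end{equation}
For a path $E$ in $Y$, let $\osc_Ex_i$ be the $\delta$--diameter of $x_i(E)$.

Suppose $w_0,\dots,w_N\in\C$ have steps $|w_{k+1}-w_k|\le\eta$, that $\delta(2\cos w_k,2\cos w_0)\le H$ for all $k$, and that $H+\eta\le1$. Then
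\begin{equation}\label{eq:unfold}
|w_N-w_0|\le3H+\eta .
\end{equation}
Indeed, the sequence lies in the discs of radius $H$ about the points of $\pm w_0+2\pi\Z$. Apart from the disc about $w_0$, it can reach at most one of them, and that one has its centre within $2H+\eta$ of $w_0$. The same bound holds for continuous paths, with $\eta=0$.

\begin{lemma}\label{lem:long}
Let $E$ be a path on which $|\kappa|\le r^4$, $|x_{i\pm1}|\le3$ and $\delta(x_i,\{\pm2\})\ge\eta$, and suppose $\osc_Ex_{i\pm1}\le H$. If $H+r^2/\eta$ is smaller than an absolute constant, then $\osc_Ex_i=O\big((H+r^2/\eta)/a_i\big)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:fan} to $P_i$, with $\lambda=e^{\mathrm{i}w}$ and $w$ continuous along $E$. By \eqref{eq:holder}, $|AB-1|\le r^4/\eta^2$. Since $|A+B|\le3$, the function $A$ is bounded away from $0$ and $\infty$. Write $A=e^{\mathrm{i}u}$ with $u$ continuous. Then
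\[
x_{i-1}=2\cos u+O(r^4/\eta^2),\qquad x_{i+1}=2\cos(u+a_iw)+O(r^4/\eta^2),
\]
where the second estimate follows in the same way from $A\lambda^{a_i}$ and $B\lambda^{-a_i}$. By \eqref{eq:holder} and \eqref{eq:unfold}, both $u$ and $u+a_iw$ vary by $O(H+r^2/\eta)$. Hence so does $a_iw$.
\end{proof}

A hyperbolic automorphism of the torus stretches every small arc, either forwards or backwards in time. The next proposition is a uniform perturbation of this fact.

\begin{proposition}\label{pro:osc}
There are absolute constants $C_0$ and $r_0>0$ such that, if $r<r_0$, then $\osc_Ex_l<C_0r$ for all $l$ and all paths $E$ in $\Omega$ starting at $o$.
\end{proposition}

\begin{proof}
Put $H=C_0r$. We will choose $C_0\ge1$ first and $r_0$ afterwards; the implied constants below do not depend on $C_0$. There are only finitely many functions $x_l$. So if the statement fails, we can shorten a path to obtain $E$ with $\osc_Ex_l\le H$ for all $l$ and $\osc_Ex_i=H$ for some $i$. Since $x_l(o)\in[-2,2]$, we have $|x_l|\le3$ on $E$ for all $l$. We first show that
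\begin{equation}\label{eq:short}
\osc_Ex_l\ge H/10\quad\Longrightarrow\quad a_l=O(1).
\end{equation}
By connectedness, at some point of $E$ the value of $x_l$ has distance at least $H/20$ from $\{\pm2\}$. Follow $E$ from that point, in a suitable direction, until $x_l$ has moved by $H/40$. On this subpath, Lemma~\ref{lem:long} with $\eta=H/40$ gives $H/40=O(H/a_l)$. This proves \eqref{eq:short}.

Call $(w,w')\in\C^2$ a \emph{lift} of $(x,y,z)$ if $x=2\cos w$, $y=2\cos w'$ and $|z-2\cos(w+w')|\le r^2$. The identity
\begin{equation}\label{eq:factor}
\big(z-2\cos(w+w')\big)\big(z-2\cos(w-w')\big)=\kappa
\end{equation}
shows that $P_i$ has a lift at every point of $E$. A lift at one point is within $O(r)$ of a lift at any sufficiently close point, uniformly along $E$. To see this, perturb $(w,w')$ so that the cosines are correct at the new point and the first factor in \eqref{eq:factor} has modulus at most $2r^2$. If the result is not a lift, then the second factor has modulus at most $r^2$, and so $|4\sin w\sin w'|\le3r^2$. One of $w,w'$ is then within $O(r)$ of a point of $\pi\Z$, and reflecting it in that point gives a lift.

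Take two points of $E$ at which the values of $x_i$ have distance $H$. Subdividing the path between them, we obtain lifts $(w_{i-1}^k,w_i^k)$ of $P_i$, for $0\le k\le N$, with steps $O(r)$. Define $w_l^k$ for all $l$ by $w^k_{l+1}=a_lw^k_l+w^k_{l-1}$. Suppose $|l-i|\le4$, and that the exponents used to compute $x_l$ from $P_i$ obey the bound in \eqref{eq:short}. Then $x_l$ is one of boundedly many polynomials in $P_i$. So $x_l=2\cos w_l^k+O(r^2)$ at the $k$--th point, and the sequence $(w_l^k)_k$ has steps $O(r)$. By \eqref{eq:holder} and \eqref{eq:unfold},
\begin{equation}\label{eq:increment}
|w_l^N-w_l^0|\le3\osc_Ex_l+O(r).
\end{equation}

Put $U_l=\operatorname{Re}\big(\zeta(w_l^N-w_l^0)\big)$, where $|\zeta|=1$ is chosen so that $U_i\ge H$. Since $U_{i+1}-U_{i-1}=a_iU_i\ge H$, either $U_{i+1}\ge H/2$ or $-U_{i-1}\ge H/2$. In the first case the recursion gives
\[
U_{i+1}\ge\tfrac12H,\qquad U_{i+2}\ge\tfrac32H,\qquad U_{i+3}\ge2H,\qquad U_{i+4}\ge\tfrac72H .
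\]
By \eqref{eq:short}, $a_i$ is bounded, so \eqref{eq:increment} holds for $l=i+1$. If $C_0$ is large, it gives $\osc_Ex_{i+1}\ge H/10$, and so $a_{i+1}$ is bounded. In the same way, $a_{i+2}$ and $a_{i+3}$ are bounded. Then \eqref{eq:increment} for $l=i+4$ gives $\frac72H\le3H+O(r)$, which is false for large $C_0$. In the second case, the same argument applies to the sequence $(-1)^kU_{i-k}$.
\end{proof}

\subsection{Approximate square roots}\label{sec:roots}

Let $m$ be a large integer, and put
\[
\Lambda=m^2,\qquad r=m^{-7}.
\]
Fix an index $i$, and write vectors in the basis $(v_{i-1},v_i)$. Let $\alpha=v_j$, where $j\ge i$ is the largest index with $|v_j|\le\Lambda$. Let $\beta=v_{j'}$, where $j'\le i-1$ is the smallest index with $|v_{j'}|\le\Lambda$. The recursion for the $v_l$ shows that
\[
\alpha=|\alpha|\,(\omega,1),\qquad\beta=\pm|\beta|\,(1,-\omega'),\qquad a_j|\alpha|\ge\Lambda/2,\qquad a_{j'}|\beta|\ge\Lambda/2,
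\]
where $\omega,\omega'\in[0,1]$. For $s=(s_1,s_2)\in\R^2$, define
\[
\ell(s)=\omega s_1+s_2,\qquad\ell'(s)=s_1-\omega's_2,\qquad G(s)=\left(\frac{2\,\ell(s)\,\ell'(s)}{1+\omega\omega'}\right)^{2}.
\]

\begin{proposition}\label{pro:root}
Suppose that at $o$ the pair $\Theta_i$ is represented by $rs$, where $\ell(s),\ell'(s)\in[\frac16,\frac13]$. Then there is a holomorphic function $f$ on $\Omega$ such that, everywhere on $\Omega$,
\[
f^2=\kappa/r^4+G(s)+O(m^{-2}).
\]
\end{proposition}

\begin{proof}
We have $x_j(o)=2\cos(r|\alpha|\ell(s))$. Consider a path in $\Omega$ from $o$ on which $\delta(x_j,x_j(o))\le r|\alpha|/12$. On this path $\delta(x_j,\{\pm2\})\ge r/12$. By Proposition~\ref{pro:osc} and Lemma~\ref{lem:long}, the oscillation of $x_j$ is $O(r/a_j)=O(r|\alpha|/\Lambda)$. For large $m$ this is less than $r|\alpha|/12$. By continuity, $\delta(x_j,x_j(o))=O(r|\alpha|/\Lambda)$ on all of $\Omega$. The same argument applies to $x_{j'}$. Since $(r\Lambda)^2\le1/\Lambda$, it follows that on $\Omega$,
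\begin{equation}\label{eq:product}
(x_j^2-4)(x_{j'}^2-4)=16\,r^4|\alpha|^2|\beta|^2\ell(s)^2\ell'(s)^2\big(1+O(1/\Lambda)\big).
\end{equation}

Take a basis of $\pi_1(S)$ whose trace coordinates are $P_i$. Let $g$ and $h$ be primitive words of length at most $2\Lambda$ in this basis that represent $\alpha$ and $\beta$. Put $q=|\det(\alpha,\beta)|=|\alpha||\beta|(1+\omega\omega')$, and consider
\[
\Phi=\tr[g,h]-2-q^2\kappa
\]
as a polynomial in $P_i$. Every point of the polydisc of radius $\Lambda^{-2}$ about $(2,2,2)$ is the character of a pair
\[
\begin{pmatrix}\lambda_1&u\\0&\lambda_1^{-1}\end{pmatrix},\qquad\begin{pmatrix}\lambda_2&0\\u&\lambda_2^{-1}\end{pmatrix}
\]
within $O(1/\Lambda)$ of the identity. Words of length $O(\Lambda)$ in these matrices are bounded, and $\kappa=O(\Lambda^{-4})$ on the polydisc. So $\Phi=O(1)$ there. By Proposition~\ref{pro:osc} and \eqref{eq:factor}, $P_i(\Omega)$ lies within $O(r^2)$ of $(2,2,2)$. Now \eqref{eq:third} and the Schwarz lemma give $\Phi=O(\Lambda^6r^6)$ on $\Omega$.

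Let $f=(2\tr gh-x_jx_{j'})/(2qr^2)$. Applying \eqref{eq:square} to the pair $(g,h)$ gives
\[
f^2=\frac{\kappa}{r^4}+\frac{(x_j^2-4)(x_{j'}^2-4)}{4q^2r^4}+\frac{\Phi}{q^2r^4}.
\]
By \eqref{eq:product}, the second term is $G(s)+O(m^{-2})$. The third is $O(\Lambda^6r^2)=O(m^{-2})$.
\end{proof}

\subsection{From square roots to gonality}\label{sec:cube}

Bounds for gonality from the conformal invariance of energy go back to Li and Yau~\cite{LY}, and were combined with expansion of monodromy by Ellenberg, Hall and Kowalski~\cite{EHK}. We only have information on an open subset of $Y$, so we use a test function with small support, as in Korevaar~\cite{Ko}.

\begin{proposition}\label{pro:cube}
Let $\tau$ be a non-constant meromorphic function on a compact Riemann surface $Y$, and let $\Omega$ be a component of $\{|\tau|<1\}$. Let $m\ge2$ and $\epsilon>0$, and suppose $\tau_1,\dots,\tau_m\in[-\frac12,0]$ are pairwise at least $10\epsilon$ apart. If there are holomorphic functions $f_j$ on $\Omega$ with $|f_j^2-(\tau-\tau_j)|\le\epsilon$, then
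\[
2^m=O\big(m\,\epsilon^{-2}\,\gamma(Y)\big).
\]
\end{proposition}

\begin{proof}
The map $\tau$ makes $\Omega$ a finite branched cover of the unit disc. Let $\Delta$ be the disc of radius $\epsilon$ about $\mathrm{i}/2$. Consider the loop that runs horizontally from $\mathrm{i}/2$ to $\tau_j+\mathrm{i}/2$, then down to $\tau_j+5\epsilon\mathrm{i}$, once around the circle of radius $5\epsilon$ about $\tau_j$, and back. For $t\in\Delta$, let $\Gamma_j(t)$ be its translate based at $t$. These loops have length $O(1)$, lie in the unit disc, and stay at distance at least $4\epsilon$ from every $\tau_k$.

Fix branches of $\sqrt{\tau-\tau_j}$ on $\Delta$. On $\Omega'=\Omega\cap\tau^{-1}(\Delta)$, let $\sigma_j$ be the sign of the real part of $f_j/\sqrt{\tau-\tau_j}$. Over all our loops, $|f_j^2/(\tau-\tau_j)-1|\le\frac14$. So $\sigma\colon\Omega'\to\{\pm1\}^m$ is locally constant, and continuation along $\Gamma_j(t)$ changes $\sigma_j$ and no other sign. For almost all $t$ the loop avoids the critical values, and continuation permutes the fibre over $t$. In particular, every sign vector occurs.

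Give $\Delta$ its area measure, scaled to have mass one, and let $\nu$ be the pull-back to $\Omega'$. Then $\nu(\Omega')\ge2^m$. Let $F\colon Y\to\mathbb P^1$ have degree $\gamma=\gamma(Y)$, and put $V=2^m/18$. The finite measure $F_*\nu$ on $\C$ is absolutely continuous. Choose a Euclidean disc of least radius among those of measure $V$. The concentric disc of twice the radius is covered by nine discs of smaller radius than the first, so it has measure at most $9V$. Let $\chi$ equal $1$ on the first disc, equal $0$ outside the second, and be linear in the radius in between. By conformal invariance, $\psi=\chi\circ F$ satisfies
\begin{equation}\label{eq:test}
\int_Y|\nabla\psi|^2=3\pi\gamma,\qquad\int\psi^2\,d\nu\ge V,\qquad\nu\{\psi\ne0\}\le2^{m-1}.
\end{equation}

Give $\{\pm1\}^m\times\Delta$ the product of counting measure and the measure on $\Delta$, and define
\[
u(\varsigma,t)=\Big(\sum_{y\in\Omega',\ \tau(y)=t,\ \sigma(y)=\varsigma}\psi(y)^2\Big)^{1/2},
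\]
where points are counted with multiplicity. Then $\int u^2\ge V$, and $u$ vanishes on at least half of the space. If $\bar u$ is the mean of $u$, the Cauchy--Schwarz inequality gives $\int(u-\bar u)^2\ge V/2$. The variance on a product is at most the sum of the mean variances in the separate factors. Together with the Poincar\'e inequality on $\Delta$, this yields
\begin{equation}\label{eq:poincare}
\frac V2\le O(\epsilon^2)\int|\nabla_tu|^2+\sum_{j=1}^m\int\big(u(\varsigma,t)-u(\varsigma^j,t)\big)^2,
\end{equation}
where $\varsigma^j$ is $\varsigma$ with its $j$--th sign changed.

For a regular value $t$, let $e(t)$ be the sum of $|\nabla\psi|^2$ over the fibre of $t$ in $\Omega$, with gradients taken in the coordinate $\tau$. By \eqref{eq:test}, the integral of $e$ over the unit disc with respect to ordinary area is at most $3\pi\gamma$. The function $u$ is continuous, and locally Lipschitz away from the finitely many critical values. It satisfies $\sum_\varsigma|\nabla_tu|^2\le e(t)$, so the first term on the right of \eqref{eq:poincare} is $O(\gamma)$. Let $y'$ denote the continuation of $y$ along $\Gamma_j(t)$. The triangle and Cauchy--Schwarz inequalities give
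\[
\sum_\varsigma\big(u(\varsigma,t)-u(\varsigma^j,t)\big)^2\le\sum_{y\in\Omega',\ \tau(y)=t}\big(\psi(y)-\psi(y')\big)^2=O\Big(\int_{\Gamma_j(t)}e\,|d\tau|\Big).
\]
The loops $\Gamma_j(t)$ are translates of one another. So by Fubini's theorem, the mean of the last expression over $\Delta$ is $O(\gamma/\epsilon^2)$. Hence $V=O(m\gamma/\epsilon^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
Let $m$ be large in terms of $a_*$, and keep $\Lambda=m^2$ and $r=m^{-7}$. Put $\eta=r/m^2$, $L_1=\lceil\eta^{-C_1}\rceil$ and $L=(2\Lambda+1)^4L_1$. Assume that $p\ge L^{1320}$.

Proposition~\ref{pro:generic} gives a reducible point with $L$ distinct $L$--generic pairs $\Theta_i$. At least $L_1$ of their indices have the same coordinates for $\alpha$ and $\beta$, and hence the same $\ell$, $\ell'$ and $G$. Define $s^*$ by $\ell(s^*)=\ell'(s^*)=\frac14$. Apply Lemma~\ref{lem:galois} to these $L_1$ pairs, with $s_0=rs^*$ and $N$ the order of $\theta$. Choose an automorphism of $\C$ that raises $N$--th roots of unity to the resulting power $k$. The $P_i$ have integer coefficients, so the image of $C$ is a cycle with the same sequence $(a_i)$ and the same gonality. It has a reducible point $o$ with homomorphism $k\theta$. Replace $C$ by this image.

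There is now a line passing within $m^{-2}$ of $s^*$, each point of which is within $m^{-2}$ of a point $s$ such that $rs$ represents one of our pairs $\Theta_i$ at $o$. The line contains a segment of length $1/20$ in the closed disc of radius $1/30$ about $s^*$. On the concentric disc of radius $1/20$, we have $\ell,\ell'\in[\frac16,\frac13]$ and $0<G<\frac12$, and $G$ has Lipschitz constant $O(1)$. Since $\ell$ and $\ell'$ are independent, $G$ is not constant on any such segment. The set of these segments and of the parameters $\omega,\omega'$ is compact. So the values of $G$ on our segment fill an interval of length at least an absolute constant $c_1>0$.

We can therefore choose $m$ of the points $s$ whose values $G(s)$ are pairwise at least $c_1/2m$ apart. By Proposition~\ref{pro:root}, the hypotheses of Proposition~\ref{pro:cube} hold for $\tau=\kappa/r^4$, the numbers $\tau_j=-G(s)$, and $\epsilon=c_1/20m$. Hence
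\[
2^m=O\big(m^3\gamma(C)\big).
\]
Since $L$ is bounded by a fixed power of $m$, we may take $m=\lfloor p^{2c}\rfloor$ for a small absolute constant $c>0$. For large $p$ this gives $\gamma(C)\ge\exp(p^c)$.
\end{proof}

\section{Canonical curves}\label{sec:canonical}

We now associate a long cycle with each canonical curve $X_0$ of $\SL(2,\C)$--characters of a manifold in Theorem~\ref{thm:main}.

\subsection{Once-punctured torus bundles}

Let $\mathtt A=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\mathtt B=\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$. If the bundle $M_\varphi$ is hyperbolic, then in a suitable basis $(v_1,v_0)$ its monodromy acts on homology as
\[
\varphi_*=\pm\mathtt A^{a_1}\mathtt B^{-a_2}\cdots\mathtt A^{a_{n-1}}\mathtt B^{-a_n},
\]
with $n$ even and all $a_i\ge1$; see~\cite[Proposition 2.1]{GF}. Extend $(a_i)$ periodically. Then $\varphi_*v_i=\pm v_{i+n}$, so every irreducible curve in $X_\varphi(S)$ is a cycle.

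\begin{proof}[Proof of Corollary~\ref{cor:periodic}]
The curve is a cycle for the sequence associated with $\varphi$, and the maps $P_{1+jn}$ with $0\le j<k$ are distinct on it. Apply Theorem~\ref{thm:cycle} with $a_*=\max a_i$.
\end{proof}

\begin{proposition}\label{pro:bundle}
Suppose $\varphi$ is primitive, and let $C\subseteq X_\varphi(S)$ be the closure of the image of $X_0$ under restriction to the fibre. Then $C$ is a cycle of length at least $n/2$ on which no $x_i$ is constant, and $\gamma(X_0)\ge\gamma(C)$.
\end{proposition}

\begin{proof}
The trace of the longitude is non-constant, so $C$ is a curve and $\gamma(X_0)\ge\gamma(C)$. If $x_i$ were constant, then evaluating at a reducible point would give $x_i\in[-2,2]$. (The existence of reducible points and Lemma~\ref{lem:count} do not use $p>6$.) But an essential simple closed curve on the fibre is not peripheral in $M_\varphi$, so it is loxodromic under the discrete and faithful representation $\rho_0$.

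Suppose $P_i=P_j$ on $C$, where $j-i$ is positive and even. The element $\psi\in\SL(2,\Z)$ that takes $(v_{i-1},v_i)$ to $(v_{j-1},v_j)$ has trace greater than two, and it fixes the character of $\rho_0|_{\pi_1(S)}$. So it is induced by an element of the normaliser of $\rho_0(\pi_1(S))$ in $\PSL(2,\C)$. This normaliser is discrete and contains the lattice $\rho_0(\pi_1(M_\varphi))$, which therefore has finite index in it. Hence a non-trivial power of $\psi$ is a power of $\varphi_*$. The centraliser of this power in $\PSL(2,\Z)$ is infinite cyclic, and $\varphi_*$ generates it by primitivity. So $v_j=\pm v_{i+en}$ for some $e$, and $n$ divides $j-i$. Thus $P_2,P_4,\dots,P_n$ are distinct on $C$.
\end{proof}

\subsection{Two-bridge knots}

Let $M$ be the complement of the hyperbolic two-bridge knot with continued fraction $[a_1,\dots,a_n]$, where $a_i\ge1$ and $a_1,a_n\ge2$. Essential simple loops on the four-punctured bridge sphere are indexed by slopes, which we view as primitive vectors up to sign. The two rational tangles have slopes $v_0$ and $v_{n+1}$. Let $\mathcal N$ be the set of slopes whose loops are null-homotopic in $M$. Lee and Sakuma~\cite[Main Theorem 2.3]{LS} prove that $\mathcal N$ is the orbit of $\{v_0,v_{n+1}\}$ under the group generated by the reflections in the Farey edges that end at $v_0$ or at $v_{n+1}$.

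The substitution in the next proof is a known correspondence between cubic surfaces, related to the transformations of the sixth Painlev\'e equation; see Cantat and Loray~\cite{CL}.

\begin{proposition}\label{pro:knot}
There is a cycle $C$ of length at least $n/4$ with $\gamma(X_0)\ge\gamma(C)/8$ that satisfies the hypothesis on the $x_i$ in Theorem~\ref{thm:cycle} with $a_*=4$.
\end{proposition}

\begin{proof}
Let $\mu\in\C(X_0)$ be the trace of a meridian, and let $J_v$ be the trace of the loop of slope $v$. Let $J,J',J''$ be the traces at the vertices of a Farey triangle, and let $J,J',\bar J''$ be those of an adjacent triangle. All four boundary traces equal $\mu$, so the Fricke relations for the four-punctured sphere read
\[
(2+\mu^2-J-J'-J'')^2=(2-J)(2-J')(2-J''),\qquad J''+\bar J''=2\mu^2-JJ'.
\]
Consider the triangle $v_0,v_1,v_0+v_1$. In an extension of $\C(X_0)$ of degree at most $8$, choose square roots $x,y,z$ of $2-J$, $2-J'$, $2-J''$ with $xyz=2+\mu^2-J-J'-J''$. Then $\kappa(x,y,z)=-\mu^2$ is non-constant. So $(x,y,z)$ parametrises an irreducible curve $C\subset X(S)$, and $\gamma(X_0)\ge\gamma(C)/8$. With $\bar z=xy-z$, we compute
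\[
(2-z^2)+(2-\bar z^2)=-2\kappa-(2-x^2)(2-y^2).
\]
Induction over the Farey triangles now gives $J_v=2-I_v^2$ for every slope $v$. In particular, $x_0=x_{n+1}=0$ on $C$.

Extend $(a_i)$ periodically with period $a_1,\dots,a_n,4,a_n,\dots,a_1,4$. We have $F_4(x,0,z)=(0,x,z)$. So on $C$, and up to sign changes, $F_4$ takes $P_{n+1}$ to $\bar P_{n+1}$ and takes $\bar P_1$ to $P_1$. Each $F_k$ normalises the group of sign changes, and $F_{a_i}\circ\bar P_{i+1}=\bar P_i$. Hence one full period permutes the finitely many sign changes of $P_1|_C$, and $C$ is a cycle.

Suppose $I_v$ is constant on $C$. Evaluating at a reducible point shows that $J_v$ is a constant in $[-2,2]$. Under the discrete and faithful representation, the loop of slope $v$ is then trivial or parabolic. A parabolic element is peripheral and so has non-constant trace. Therefore $I_v$ is constant if and only if $v\in\mathcal N$.

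Let $d_i$ be the distance from $v_i$ to $\mathcal N$ in the Farey graph, for $0\le i\le n+1$. The reflection group above has a fundamental domain that contains all Farey triangles crossed by the geodesic from $v_0$ to $v_{n+1}$; see~\cite[\S2]{LS}. Folding onto this domain takes edges to edges, fixes each of these $v_i$, and takes $\mathcal N$ to $\{v_0,v_{n+1}\}$. So $d_i$ is the distance from $v_i$ to $\{v_0,v_{n+1}\}$. Each edge $\{v_l,v_{l+1}\}$ separates the earlier $v_k$ from the later ones, and hence
\[
d_i\ge\tfrac12\min(i,\,n+1-i).
\]
In particular, $x_1,\dots,x_n$ are non-constant. Apart from the indices of the inserted exponents $4$, every $x_i$ is one of these up to sign. This verifies the hypothesis with $a_*=4$.

If $P_i=P_j$ on $C$, then the element $\psi\in\GL(2,\Z)$ that takes $(v_{i-1},v_i)$ to $(v_{j-1},v_j)$ satisfies $I_{\psi v}=I_v$ on $C$ for all $v$. So $\psi$ preserves $\mathcal N$, and $d_i=d_j$. The sequence $d_1,\dots,d_{n+1}$ changes by at most one at each step, reaches at least $n/4$, and ends at $0$. Hence the length is at least $n/4$.
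\end{proof}

\subsection{Volume}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:basic}, we may assume that $X_0$ is a curve of $\SL(2,\C)$--characters. In both families, $\vol(M)<2v_8n<8n$ by~\cite[Appendix B]{GF}, where $v_8$ here denotes the volume of the regular ideal octahedron. Let $c'$ be the exponent in Theorem~\ref{thm:cycle}. If $n$ exceeds an absolute constant, then Propositions~\ref{pro:bundle} and~\ref{pro:knot} give
\[
\gamma(X_0)\ge\tfrac18\exp\big((n/4)^{c'}\big).
\]
For the remaining $n$, the volume is bounded and $\gamma(X_0)\ge1$. So the theorem holds for a sufficiently small $c$.
\end{proof}

\begin{remark}\label{rem:sharp}
Restriction to the fibre has degree at most two on $X_0$~\cite[Theorem 1]{TY}, and the canonical curves of $M_\varphi$ and $M_{\varphi^k}$ have the same images up to sign changes. So gonality is bounded along the cyclic covers of a fixed bundle, and primitivity is necessary in Theorem~\ref{thm:main}.

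The equations $\theta\circ\varphi_*=\pm\theta$ have at most $2|\tr\varphi_*|$ solutions. The proof of Lemma~\ref{lem:count} therefore gives $\gamma(X_0)\le2D\le8|\tr\varphi_*|$. If all $a_i\le2$, then $|\tr\varphi_*|\le2\cdot3^n$, whereas $\vol(M_\varphi)\ge n$ by~\cite[Appendix B]{GF}. For these bundles the gonality is at most exponential in the volume.
\end{remark}

\end{document}
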